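\documentclass[11pt, reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}

\title{A quasi-polynomial Hammersley-Welsh bound\\ for planar self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $c_n$ be the number of $n$-step self-avoiding walks from the origin of $\Z^2$, and let $\mu_c$ be the connective constant. The ratio $c_n/\mu_c^n$ is conjectured to grow like a power of $n$. The known upper bounds are stretched exponentials, from the $\exp[O(n^{1/2})]$ of Hammersley and Welsh (1962) to the $\exp[o(n^{1/3})]$ of Lu (2026). We prove that
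\[
c_n\leq \exp\left[O\bigl((\log n)^5\bigr)\right]\mu_c^n .
\]
The main step is an entropy argument showing that, at criticality, pairs of mutually avoiding bridges with adjacent starting points have at most polylogarithmically more weight than single bridges.
\end{abstract}

\section{Introduction}

A \textbf{self-avoiding walk} on $\Z^d$ is a nearest-neighbour path whose vertices are distinct. Let $c_n$ count the self-avoiding walks that start at the origin and take $n$ steps. Since $c_{n+m}\leq c_nc_m$, the \textbf{connective constant} $\mu_c=\lim c_n^{1/n}$ exists, and $c_n\geq\mu_c^n$ for every $n$. We write $z_c=\mu_c^{-1}$, and refer to \cite{MS} for background.

The ratio $c_n/\mu_c^n$ is expected to grow at most polynomially in every dimension. Hara and Slade \cite{HS} proved that it is bounded when $d\geq5$. For $d=3,4$, Kesten \cite{KestenII} bounded it by $\exp[O(n^{2/(d+2)}\log n)]$. For $d=2$, Nienhuis \cite{Nienhuis} predicted that it is of order $n^{11/32}$.

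Rigorous results on $\Z^2$ have been much weaker than this prediction. The bound $\exp[O(n^{1/2})]$ of Hammersley and Welsh \cite{HW} stood until Hutchcroft \cite{Hutchcroft} lowered it to $\exp[o(n^{1/2})]$, using the sub-ballisticity theorem of Duminil-Copin and Hammond \cite{DCH}. Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP} have since made this improvement effective. Duminil-Copin, Ganguly, Hammond and Manolescu \cite{DGHM} obtained $\exp[O(n^{1/2-\delta})]$ along an infinite sequence of lengths, for each $\delta<1/466$. The strongest bound that we are aware of is the following recent theorem \cite{Lu}.

\begin{thm}[Lu]
Let $d=2$. Then $c_n\leq\exp[o(n^{1/3})]\mu_c^n$ as $n\to\infty$.
\end{thm}

Our main result replaces the power of $n$ in the exponent by a power of $\log n$.

\begin{thm}\label{thm:main}
Let $d=2$. There exists a constant $C$ such that
\[
c_n\leq\exp\left[C(\log n)^5\right]\mu_c^n\qquad\text{for every }n\geq2.
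\]
\end{thm}

The Hammersley-Welsh argument cuts a walk into bridges and then forgets that they avoid one another. Lu recovered part of this loss by keeping the left-right order of consecutive bridges at their common renewal levels. We keep their mutual avoidance, and show that it compensates for the cut up to a polylogarithmic factor.

To state this precisely we need some definitions. From now on $d=2$, and \emph{walk} means self-avoiding walk. Walks are viewed as polygonal curves in the $(x,y)$-plane, and are counted up to translation. We write $|\omega|$ for the number of \emph{vertices} of $\omega$, and call $w(\omega)=z_c^{|\omega|}$ its \textbf{weight}. The weight of a tuple of walks is the product of their weights, and the weight of a set is the sum of the weights of its elements. The \textbf{height} $h(\omega)$ is the number of rows that $\omega$ visits.

A \textbf{bridge} is a walk that starts in its lowest row and ends in its highest row. We also allow an empty bridge, of weight $1$ and height $0$. (Adding a vertex below the starting point turns a bridge $\beta$ into a $|\beta|$-step bridge in the sense of \cite{Hutchcroft,MS}, and this is a bijection.) Let
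\[
W(T)=w\bigl(\{\text{bridges of height at most }T\}\bigr).
\]
The \textbf{left tail} of a non-empty bridge is the curve that starts at its last vertex, goes up a distance $1/2$, and then runs horizontally to the left forever. The \textbf{right tail} is defined likewise. A \textbf{hairpin} is a pair $(\alpha,\beta)$ of non-empty bridges such that, when $\alpha$ starts at $(0,1)$ and $\beta$ starts at $(1,1)$, the union of $\alpha$ and its left tail is disjoint from the union of $\beta$ and its right tail. The tails prevent either bridge from curling around the end of the other. Let $F(n,T)$ be the weight of the set of hairpins with $|\alpha|+|\beta|\leq n$ and $h(\alpha),h(\beta)\leq T$.

Ignoring the avoidance gives $F(n,T)\leq W(T)^2$. The next theorem essentially removes one of these two factors.

\begin{thm}\label{thm:hairpin}
There exists a constant $C$ such that
\[
F(n,T)\leq C(\log n)^2\,W(T)\qquad\text{for every $n\geq3$ and $T\geq1$.}
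\]
\end{thm}

To prove it, we couple a random hairpin with an upside-down one so that the two share a segment. Exchanging their ends produces two bridges, whose entropy is controlled by $W(T)$. The exchange loses the information of where the shared segment was. We use planarity to show that this loss is small when the coupling is chosen to maximize a penalized entropy.

Theorem \ref{thm:main} also improves the rate $O(n^{-1/3})$ in Kesten's ratio limit theorem \cite{KestenI}.

\begin{corollary}\label{cor:ratio}
Let $d=2$. Then $c_{n+2}/c_n=\mu_c^2+O\bigl(n^{-1/2}(\log n)^{5/2}\bigr)$ as $n\to\infty$.
\end{corollary}

\begin{remark}
We do not obtain the conjectured polynomial bound, and our argument does not apply when $d\geq 3$. See Remark \ref{rem:limits}.
\end{remark}

\section{Proof}

Throughout this section $n\geq3$, and $C$ denotes an absolute constant that may change from line to line.

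\subsection{Proof of the counting bound}

We first deduce Theorem \ref{thm:main} from Theorem \ref{thm:hairpin}. As in \cite{Lu}, we group the bridges of the Hammersley-Welsh decomposition by scale, retain only the interaction between neighbours, and gain a factorial from the ordering of the heights. We can afford cruder estimates than those made there.

The product $\beta\beta'$ of two bridges is the bridge obtained by joining the end of $\beta$ to the start of $\beta'$ by an upward edge, with the empty bridge as the identity. Weights multiply and heights add under this product. A non-empty bridge is \textbf{irreducible} if it is not a product of two non-empty bridges, and every bridge factors uniquely into irreducible ones. The one external input to Theorems \ref{thm:main} and \ref{thm:hairpin} is Kesten's relation (\cite{KestenI}; see also \cite[Section 4.2]{MS}), which states that
\[
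\sum_{\gamma\text{ irreducible}}w(\gamma)=1 .
\]

\begin{lemma}\label{lem:renewal}
For every integer $T\geq1$,
\[
W(T)\leq T+1,\qquad W(3T+1)\leq3W(T),\qquad\text{and}\qquad
\sum_{\substack{\gamma\text{ irreducible}\\ h(\gamma)\leq2T}}w(\gamma)h(\gamma)\leq\frac{3T}{W(T)}.
\]
\end{lemma}

\begin{proof}
Let $h_1,h_2,\ldots$ be the heights of independent irreducible bridges with law $w$. By unique factorization, $W(T)$ is the expected number of $j\geq0$ for which $h_1+\cdots+h_j\leq T$. This gives the first bound. By the strong Markov property, any interval of $T+1$ integers contains at most $W(T)$ partial sums in expectation, which gives the second. Finally, let $\tau$ be the first $j$ for which $h_1+\cdots+h_j>T$. Then $\E\tau=W(T)$ and $\sum_{j\leq\tau}\min(h_j,2T)\leq3T$, so the third bound follows from Wald's identity.
\end{proof}

\begin{lemma}\label{lem:prefix}
Let $\alpha\alpha'$ and $\beta\beta'$ be bridges of height at least $T$ that are disjoint when started at $(0,1)$ and $(1,1)$ respectively. If $\alpha$ and $\beta$ are non-empty and have height less than $T$, then $(\alpha,\beta)$ is a hairpin.
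\end{lemma}

\begin{proof}
Extend $\beta\beta'$ by a downward ray from its first vertex and an upward ray from its last. The resulting simple curve $\Gamma$ divides the plane into a left and a right component. Let $\bar\alpha$ be the union of $\alpha$ and the vertical part of its tail. It is contained in $\alpha\alpha'$ and in the strip $1\leq y<T$, so it avoids $\Gamma$. It lies in the left component because it contains $(0,1)$.

The line $y=h(\beta)+1/2$ meets $\Gamma$ only at the corner of the right tail of $\beta$. Beyond that corner, the tail therefore lies in the right component. Hence $\bar\alpha$ avoids $\beta$ and its right tail. The same holds with the roles of $\alpha$ and $\beta$, and of left and right, exchanged. The horizontal parts of the two tails could meet only if each contained the corner of the other, which we have just excluded.
\end{proof}

Let $\beta^*$ be the bridge obtained by reversing $\beta$ and reflecting it in a horizontal line, so that $(\beta\beta')^*=\beta'^*\beta^*$. A \textbf{chain} is a sequence $(\beta_1,\ldots,\beta_k)$ of non-empty bridges with strictly decreasing heights such that, for each $i<k$, the bridges $\beta_i^*$ and $\beta_{i+1}$ can be placed disjointly with horizontally adjacent starting points. Let $Z_k(n,T)$ be the weight of the set of chains of $k$ bridges that have at most $n$ vertices in total and all heights in $[T,3T/2)$.

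\begin{lemma}\label{lem:chain}
$\sum_{k\geq1}2^kZ_k(n,T)\leq\exp[C(\log n)^4]$ for every integer $1\leq T\leq n$.
\end{lemma}

\begin{proof}
Write $W=W(T)$. A bridge $\beta$ with height in $[T,3T/2)$ has $2T-h(\beta)>T/2$ rows with fewer than $T$ of its rows above them and fewer than $T$ below them. Each such row determines a factorization $\beta=\eta\gamma\zeta$ with $h(\eta),h(\zeta)<T$, in which $\gamma$ is the irreducible factor containing the row. Each factorization arises from at most $h(\gamma)$ rows. The sum of $2h(\gamma)/T$ over these factorizations is therefore at least $1$.

Factor each bridge of a chain in this way, as $\beta_i=\eta_i\gamma_i\zeta_i$. By Lemma \ref{lem:prefix}, for each $i<k$ either one of $\zeta_i,\eta_{i+1}$ is empty, or else $\zeta_i^*$ and $\eta_{i+1}$ form a hairpin in one of the two orders. Thus every pair $(\zeta_i,\eta_{i+1})$ belongs to a fixed set $\mathcal J$ with
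\[
w(\mathcal J)\leq2W+2F(n,T)\leq C(\log n)^2W,
\]
where we used Theorem \ref{thm:hairpin}. Let $g$ be the total mass of the measure $2w(\gamma)h(\gamma)/T$ on irreducible bridges of height at most $2T$. Lemma \ref{lem:renewal} gives $g\leq6/W$.

Now sample the following objects independently: $\gamma_1,\ldots,\gamma_k$ from this measure, normalized; the $k-1$ pairs $(\zeta_i,\eta_{i+1})$ from $\mathcal J$, in proportion to weight; and $\eta_1,\zeta_k$ from the bridges of height at most $T$, in proportion to weight. Put $h_i=h(\eta_i)+h(\gamma_i)+h(\zeta_i)$. The previous two paragraphs show that
\[
Z_k(n,T)\leq W^2g^kw(\mathcal J)^{k-1}\,\P(h_1>\cdots>h_k).
\]
The variables $h_i$ with $i$ even and $i<k$ are independent and identically distributed, so the probability is at most $1/\lfloor(k-1)/2\rfloor!$. Setting $\lambda=12w(\mathcal J)/W$, we obtain
\[
\sum_{k\geq1}2^kZ_k(n,T)\leq12W\sum_{k\geq1}\frac{\lambda^{k-1}}{\lfloor(k-1)/2\rfloor!}=12W(1+\lambda)e^{\lambda^2}.
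\]
This suffices, since $W\leq n+1$ and $\lambda\leq C(\log n)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a walk a \textbf{half-plane walk} if its first vertex is strictly lower than all the others, and let $M(n)$ be the weight of the set of half-plane walks with at most $n$ vertices. We use the decomposition of \cite{HW}, deleting an edge at each cut as in \cite{Lu}.

Suppose that a half-plane walk $\omega$ is not a bridge, and let $v$ be its last vertex in its highest row. The step out of $v$ is downward, so the step into $v$ is horizontal. Deleting this horizontal edge splits $\omega$ into a bridge $\beta_1$ of height $h(\omega)$ and a remainder starting at $v$. After reflection in a horizontal line, the remainder is a half-plane walk of strictly smaller height. Iterating until the remainder is a bridge, we obtain a chain $(\beta_1,\ldots,\beta_k)$ of weight $w(\omega)$. The walk is determined by this chain and the directions of the $k-1$ deleted edges.

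Set $T_0=1$ and $T_{j+1}=\lceil3T_j/2\rceil$. The intervals $[T_j,3T_j/2)$ partition the positive integers, and $O(\log n)$ of them meet $[1,n]$. Splitting the chain according to these intervals and applying Lemma \ref{lem:chain} gives
\[
M(n)\leq\prod_{j:\,T_j\leq n}\Bigl(1+\sum_{k\geq1}2^kZ_k(n,T_j)\Bigr)\leq\exp\left[C(\log n)^5\right].
\]

Finally, take any $n$-step walk, and let $v$ be its last vertex in its lowest row. The part from $v$ onwards is a half-plane walk. So is the part up to $v$, once it is reversed and preceded by the vertex below $v$. These two walks determine the original one and have $n+3$ vertices in total. Hence $c_nz_c^{n+3}\leq M(n+2)^2$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
Let $\varphi_n=c_{n+2}/c_n$. Kesten proved that $\varphi_n\to\mu_c^2$ and that $\varphi_n\varphi_{n+2}\geq\varphi_n^2-C/n$ for all large $n$ (\cite{KestenI}; see also \cite[Section 7.3]{MS}). Put $\ell_n=\log(c_n/\mu_c^n)$ and $\delta_n=\ell_{n+2}-\ell_n=\log(\varphi_n/\mu_c^2)$. Then $\delta_{n+2}\geq\delta_n-C/n$ for large $n$. Summing this inequality gives, for $1\leq m\leq n/4$,
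\[
\ell_n-\ell_{n-2m}-Cm^2/n\;\leq\; m\delta_n\;\leq\;\ell_{n+2m}-\ell_n+Cm^2/n.
\]
Since $0\leq\ell_n\leq C(\log n)^5$, we deduce that $|\delta_n|\leq C(\log n)^5/m+Cm/n$. Take $m=\lceil n^{1/2}(\log n)^{5/2}\rceil$.
\end{proof}

\subsection{Proof of the hairpin bound}

It remains to prove Theorem \ref{thm:hairpin}. We begin with the geometric part of the argument.

Let $\sigma$ be a walk from a vertex $u$ to a different vertex $v$, and let $A^+,A^-,B^+,B^-$ be non-empty bridges. Draw $A^+$ with its left tail starting from $u+(0,1)$, and $B^+$ with its right tail starting from $v+(0,1)$. Draw $A^-$ with its left tail and $B^-$ with its right tail reflected in a horizontal line, starting from $u-(0,1)$ and $v-(0,1)$ respectively. Join $A^\pm$ to $u$ and $B^\pm$ to $v$ by vertical edges. Finally, draw horizontal rays to the left from $u$ and to the right from $v$. There are now three infinite curves starting at each of $u$ and $v$, which we call the upper, middle and lower \textbf{arms}.

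We call $X=(\sigma,A^+,A^-,B^+,B^-)$ a \textbf{switch} if the six arms, with their initial points removed, are disjoint from each other and from $\sigma$. See Figure \ref{fig:switch}. We call $\sigma$ the \textbf{stem}, and write $s(\sigma)=\max_\sigma y-\min_\sigma y$.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.85]
\draw[line width=2pt] (0,0)--(0.8,0)--(0.8,1)--(1.6,1)--(1.6,-0.4)--(2.3,-0.4)--(2.3,0.6)--(3,0.6);
\draw[thick] (0,0)--(0,0.7)--(-0.6,0.7)--(-0.6,1.5)--(0.4,1.5)--(0.4,2.5);
\draw[thick] (3,0.6)--(3,1.3)--(2.4,1.3)--(2.4,2.1);
\draw[thick] (0,0)--(0,-0.8)--(0.7,-0.8)--(0.7,-1.5)--(-0.2,-1.5)--(-0.2,-2.1);
\draw[thick] (3,0.6)--(3,-0.2)--(3.6,-0.2)--(3.6,-0.9)--(2.6,-0.9)--(2.6,-1.4);
\draw[dashed,->] (0.4,2.5)--(0.4,2.7)--(-2.5,2.7);
\draw[dashed,->] (2.4,2.1)--(2.4,2.3)--(5.5,2.3);
\draw[dashed,->] (-0.2,-2.1)--(-0.2,-2.3)--(-2.5,-2.3);
\draw[dashed,->] (2.6,-1.4)--(2.6,-1.6)--(5.5,-1.6);
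\draw[dashed,->] (0,0)--(-2.5,0);
\draw[dashed,->] (3,0.6)--(5.5,0.6);
\fill (0,0) circle (3pt) node[below left] {$u$};
\fill (3,0.6) circle (3pt) node[above right] {$v$};
\node at (1.25,0.3) {$\sigma$};
\node at (-1.1,1.2) {$A^+$};
\node at (-0.5,-1.1) {$A^-$};
\node at (3,1.75) {$B^+$};
\node at (4.2,-0.5) {$B^-$};
\end{tikzpicture}
\caption{A switch. The stem is bold, and the tails and middle arms are dashed.}
\label{fig:switch}
\end{figure}

A switch contains four walks, each of which follows one of $A^\pm$ backwards, then $\sigma$, and then one of $B^\pm$. We denote them by
\[
U=[A^+,\sigma,B^+],\qquad N=[A^-,\sigma,B^-],\qquad R=[A^-,\sigma,B^+],\qquad D=[A^+,\sigma,B^-].
\]
Thus $U$ and $N$ are shaped like $\cup$ and $\cap$, while $R$ rises and $D$ descends. These are plain walks, on which the position of the stem is \emph{not} marked. That position is specified by the numbers $a^\pm=|A^\pm|$ and $b^\pm=|B^\pm|$.

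Any two hairpins $f,f'$ define an \textbf{elementary switch}, in which $\sigma$ is a single step to the right, $(A^+,B^+)=f$, and $(A^-,B^-)=f'$. Its walk $U=U_f$ depends only on $f$. It also determines $f$, since the stem is the part of $U_f$ in its lowest row. Likewise $N=N_{f'}$ depends only on $f'$ and determines it.

Planarity lets us recombine switches in two ways.

\begin{lemma}\label{lem:surgery}
Let $X_1$ and $X_2$ be switches, with parts labelled by the corresponding subscripts.
\begin{enumerate}
\item If $\sigma_1=\sigma_2=\sigma$, then $(\sigma,A_1^+,A_2^-,B_1^+,B_2^-)$ is a switch.
\item Suppose that $R_1=R_2=R$, and place the switches so that these walks coincide. Suppose that $u_1$ comes strictly before $v_2$ on $R$, and let $\sigma$ be the part of $R$ from $u_1$ to $v_2$. Then $(\sigma,A_1^+,A_1^-,B_2^+,B_2^-)$ is a switch, and it satisfies
\[
U=U_1,\qquad N=N_2,\qquad\text{and}\qquad s(\sigma)\leq\max_{\sigma_2}y-\min_{\sigma_1}y.
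\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a simple polygonal curve whose two ends are horizontal rays, one to the left and one to the right. By the Jordan curve theorem, its complement has an upper and a lower component. Consider a curve that avoids $\Gamma$ and ends in a horizontal ray. It lies in the upper component if this ray is higher than the end of $\Gamma$ that has the same direction, and in the lower component if it is lower.

For the first claim, let $\Gamma$ consist of $\sigma$ and the two middle arms. The upper arms of $X_1$ lie in the upper component and the lower arms of $X_2$ lie in the lower component, so they do not meet. All the other required disjointness relations hold within $X_1$ or within $X_2$.

For the second claim, let $\Gamma$ consist of $R$ and the tails at its two ends. This curve is the same for $X_1$ and $X_2$, and is the union of the lower arm at $u_1$, the walk $\sigma$, and the upper arm at $v_2$. The other two arms of $X_1$ at $u_1$ avoid $\Gamma$ and each other, and lie in the upper component. The other two arms of $X_2$ at $v_2$ avoid $\Gamma$ and each other, and lie in the lower component. We therefore have a switch, and $U=U_1$ and $N=N_2$ by construction. Every vertex of $\sigma$ belongs to $\sigma_1\cup B_1^+$, and so has $y\geq\min_{\sigma_1}y$. It also belongs to $A_2^-\cup\sigma_2$, and so has $y\leq\max_{\sigma_2}y$.
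\end{proof}

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information, and use their basic properties freely \cite{CT}. For a random variable $Y$ that takes finitely many values, each with a positive weight, define
\[
S(Y)=\Ent(Y)+\E\log w(Y)=\sum_a\P(Y=a)\log\frac{w(a)}{\P(Y=a)}.
\]
If $G$ is an event, $S(Y\mid G)$ denotes the same quantity for the conditional law of $Y$. We need three facts:
\begin{gather}
S(Y)\leq\log w(\mathcal Y)\quad\text{if $Y$ takes values in $\mathcal Y$},\label{eq:upper}\\
S(Y)\geq\log c\quad\text{if $\P(Y=a)\leq w(a)/c$ for every $a$},\label{eq:lower}\\
0\leq S(Y)-\P(G)S(Y\mid G)-\P(G^c)S(Y\mid G^c)\leq\log2.\label{eq:split}
\end{gather}
The first is Jensen's inequality, the second is immediate, and the third holds because the middle expression equals $\Inf(Y;\mathbf 1_G)$. Terms corresponding to events of probability zero are omitted.

We now set up the variational problem. Fix integers $1\leq r\leq T\leq n$, and let $\cF$ be the set of hairpins $(\alpha,\beta)$ with $|\alpha|+|\beta|\leq n$ and
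\begin{equation}\label{eq:heights}
r\leq h(\alpha)\leq T,\qquad r\leq h(\beta)\leq\min(2r,T).
\end{equation}
We will show that
\begin{equation}\label{eq:goal}
w(\cF)\leq C\,W(T)\log n.
\end{equation}
Since $W(T)\geq1$, we may assume that $w(\cF)\geq1$. Let $\nu$ be the law on $\cF$ that is proportional to weight.

Call a switch \textbf{admissible} if $s(\sigma)\leq r$, the pairs $(A^+,B^+)$ and $(A^-,B^-)$ both satisfy the height constraints \eqref{eq:heights}, and $U=U_f$ and $N=N_{f'}$ for some $f,f'\in\cF$. There are finitely many admissible switches, and they have $a^\pm,b^\pm\in\{1,\ldots,n\}$.

In an admissible switch, the last vertex of $B^+$ is at least $r$ above $v$, and so is at least as high as every vertex of $\sigma$. Similarly, the last vertex of $A^-$ is at least as low as every vertex of $\sigma$. Since $A^-$ lies below $u$ and $B^+$ lies above $v$, it follows that $R$ is a bridge. Its height is at most $2T+r+1\leq3T+1$. In the same way, $D$ is the reflection of such a bridge. By Lemma \ref{lem:renewal},
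\begin{equation}\label{eq:straight}
\text{each of $R$ and $D$ takes values in a set of weight at most $3W(T)$.}
\end{equation}

Let $\cP$ be the set of laws on admissible switches under which $U$ and $N$ have the same marginal laws as $U_f$ and $N_f$ for $f\sim\nu$. This set is compact, and it contains the law of the elementary switch formed from two samples of $\nu$. Put $\Lambda=7\log n$, and let $X$ be a random switch whose law maximizes the continuous function
\[
\Psi(X)=S(X)-\frac{\Lambda}{r}\,\E s(\sigma)
\]
over $\cP$. Here the weight of a switch is the product of the weights of its five walks.

Given $R$, the switch $X$ is specified by the two pairs $P=(a^-,A^+)$ and $Q=(b^+,B^-)$. They record where the two remaining bridges are attached to $R$ and what they are. We set
\[
I_R=\Inf(P;Q\mid R)\qquad\text{and}\qquad I_D=\Inf\bigl((a^+,A^-);(b^-,B^+)\mid D\bigr).
\]
Reflection in a horizontal line exchanges $+$ with $-$, $U$ with $N$, and $R$ with $D$. It preserves $\cP$ and $\Psi$, so it sends maximizers to maximizers, and it exchanges $I_R$ with $I_D$.

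\begin{lemma}\label{lem:exchange}
$\displaystyle 2\log\frac{z_c^2\,w(\cF)}{3W(T)}\leq I_R+I_D$.
\end{lemma}

\begin{proof}
The pairs $(A^+,B^+)$ and $(A^-,B^-)$ are conditionally independent given $\sigma$. Indeed, by the first part of Lemma \ref{lem:surgery}, sampling them independently from their conditional laws gives another law in $\cP$. This leaves $\E\log w(X)$ and $\E s(\sigma)$ unchanged, and it would strictly increase the entropy if they were not already conditionally independent. Consequently
\[
\Ent(A^+,\sigma,B^+)+\Ent(A^-,\sigma,B^-)\leq\Ent(A^-,\sigma,B^+)+\Ent(A^+,\sigma,B^-),
\]
since the right side equals $2\Ent(\sigma)$ plus the sum of the conditional entropies of the four bridges given $\sigma$.

The triple $(A^+,\sigma,B^+)$ carries the same information as $(U,a^+,b^+)$, and similarly for the other three triples. Since $w(U)w(N)=w(R)w(D)$, we deduce that
\begin{multline}\label{eq:four}
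S(U)+S(N)-S(R)-S(D)\\
\leq\Ent(a^-,b^+\mid R)+\Ent(a^+,b^-\mid D)-\Ent(a^+,b^+\mid U)-\Ent(a^-,b^-\mid N).
\end{multline}
The definition of $\cP$ gives $S(U)=S(N)=\log(z_c^2w(\cF))$, while $S(R),S(D)\leq\log(3W(T))$ by \eqref{eq:upper} and \eqref{eq:straight}. It therefore suffices to bound the right side of \eqref{eq:four} by $I_R+I_D$.

As $a^-$ is a function of $P$ and $b^+$ is a function of $Q$, the chain rule gives
\begin{align*}
\Ent(a^-,b^+\mid R)&=\Ent(a^-\mid R,Q)+\Ent(b^+\mid R,P)+\Inf(a^-;Q\mid R)+\Inf(P;b^+\mid R,a^-)\\
&\leq\Ent(a^-\mid R,Q)+\Ent(b^+\mid R,P)+I_R.
\end{align*}
Now $(R,Q)$ determines $(N,b^-)$, and $(R,P)$ determines $(U,a^+)$. This yields the first of the following inequalities, and the second follows by reflection:
\begin{align*}
\Ent(a^-,b^+\mid R)&\leq\Ent(a^-\mid N,b^-)+\Ent(b^+\mid U,a^+)+I_R,\\
\Ent(a^+,b^-\mid D)&\leq\Ent(a^+\mid U,b^+)+\Ent(b^-\mid N,a^-)+I_D.
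\end{align*}
To conclude, add them and use $\Ent(a^+\mid U,b^+)+\Ent(b^+\mid U,a^+)\leq\Ent(a^+,b^+\mid U)$, together with the same bound for $N$.
\end{proof}

If we could resample $P$ and $Q$ independently given $R$, then maximality would force $I_R=0$. There are two obstacles: $u$ must come before $v$, and the stem must not become too tall. The next lemma shows that they cost only $\log\log n+O(1)$.

\begin{lemma}\label{lem:information}
Let $K=\lceil\log n\rceil$. Then $I_R,I_D\leq\log K+C$.
\end{lemma}

\begin{proof}
By reflection, it suffices to bound $I_R$ for every maximizer. We construct a competitor $X'$ and compare $\Psi(X')$ with $\Psi(X)$.

\medskip\noindent\emph{Two copies with the same $R$.}
Let $i=a^-+1$ and $j=|R|-b^+$ be the positions of $u$ and $v$ along $R$. Let $q_i,q_j:(0,1)\to\Z$ be the quantile functions of their conditional laws given $R$. These functions are non-decreasing, and $q_i+1\leq q_j$ pointwise because $i+1\leq j$.

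Sample $R$, and independently sample $t$ uniformly from $\{1,\ldots,K\}$. Given $(R,t)$, choose $\xi_1$ and $\xi_2$ independently, with $\xi_1$ uniform on $(\frac{t-1}K,\frac tK)$ and $\xi_2$ uniform on $(\frac tK,\frac{t+1}K)$ modulo $1$. Given all of this, independently sample $X_1$ from the law of $X$ conditioned on $R$ and on $i=q_i(\xi_1)$, and $X_2$ from the law of $X$ conditioned on $R$ and on $j=q_j(\xi_2)$.

Each of $\xi_1,\xi_2$ is uniform on $(0,1)$ and independent of $R$, so $X_1$ and $X_2$ both have the law of $X$. If $t<K$, then $\xi_1<\xi_2$, and so $u_1$ comes strictly before $v_2$. Moreover, $X_1$ and $X_2$ are conditionally independent given $(R,t)$, whence $\Inf(P_1;Q_2\mid R)\leq\Ent(t)=\log K$.

Let $Y=(R,P_1,Q_2)$, with weight $w(R)w(A_1^+)w(B_2^-)$. The pairs $(R,P_1)$ and $(R,Q_2)$ have the same laws as $(R,P)$ and $(R,Q)$, so that
\begin{equation}\label{eq:gain}
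S(Y)=S(X)+I_R-\Inf(P_1;Q_2\mid R)\geq S(X)+I_R-\log K.
\end{equation}

\medskip\noindent\emph{The competitor.}
Place $X_1$ and $X_2$ so that their common walk $R$ starts at the origin, and define
\[
\Delta=\max_{\sigma_2}y-\min_{\sigma_1}y,\qquad G=\{t<K\text{ and }\Delta\leq r\},\qquad p=\P(G^c).
\]
On $G$, let $X'$ be the switch given by the second part of Lemma \ref{lem:surgery}. It is admissible, and its walks $U'$ and $N'$ are $U_1$ and $N_2$. On $G^c$, take fresh independent samples from the conditional laws of $U_1$ and $N_2$ given $G^c$, and let $X'$ be the elementary switch that has these as its walks $U'$ and $N'$. This switch is also admissible. Overall, $U'$ has the law of $U_1$ and $N'$ has the law of $N_2$, so the law of $X'$ belongs to $\cP$.

\medskip\noindent\emph{Its entropy.}
On $G$, the variables $X'$ and $Y$ determine each other and have the same weight. Hence $S(X'\mid G)=S(Y\mid G)$.

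By \eqref{eq:straight} and Lemma \ref{lem:renewal}, $Y$ takes values in a set of weight at most
\[
3n^2W(T)^3\leq3n^2(n+1)^3\leq n^7.
\]
Hence $S(Y\mid G^c)\leq\Lambda$ by \eqref{eq:upper}. Given $G^c$, the two hairpins that form $X'$ are independent, and each takes any value $f$ with probability at most $\nu(f)/p\leq w(f)/p$. Hence $S(X'\mid G^c)\geq2\log(pz_c)$ by \eqref{eq:lower}. Applying \eqref{eq:split} to both $X'$ and $Y$, we obtain
\begin{equation}\label{eq:loss}
S(X')\geq S(Y)-\log2-p\Lambda+2p\log(pz_c)\geq S(Y)-p\Lambda-C.
\end{equation}

\medskip\noindent\emph{Its stem.}
Since $X_1$ and $X_2$ both have the law of $X$, we have $\E\Delta=\E s(\sigma)$. By \eqref{eq:heights}, we always have
\[
\Delta\geq y(v_2)-y(v_1)=h(B_1^+)-h(B_2^+)\geq-r.
\]
The event $G^c$ is the disjoint union of $\{t=K\}$, which has probability $1/K$, and an event of probability $p-1/K$ on which $\Delta>r$. Thus $\E[\Delta\mathbf 1_{G^c}]\geq r(p-2/K)$. The stem $\sigma'$ of $X'$ satisfies $s(\sigma')\leq\Delta$ on $G$ and $s(\sigma')=0$ on $G^c$, so
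\begin{equation}\label{eq:stem}
\E s(\sigma')\leq\E[\Delta\mathbf 1_G]\leq\E s(\sigma)-r(p-2/K).
\end{equation}

When we combine \eqref{eq:gain}, \eqref{eq:loss} and \eqref{eq:stem}, the two terms $p\Lambda$ cancel, leaving
\[
0\geq\Psi(X')-\Psi(X)\geq I_R-\log K-C-2\Lambda/K.
\]
Since $\Lambda/K\leq7$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hairpin}]
Lemmas \ref{lem:exchange} and \ref{lem:information} together give \eqref{eq:goal}. We may assume that $T\leq n$, because $F(n,T)=F(n,n)$ for larger $T$ and $W$ is increasing. By reflection in the line $x=1/2$, the hairpins with $h(\beta)\leq h(\alpha)$ account for at least half of $F(n,T)$. Each of these satisfies \eqref{eq:heights} for some power of two $r\leq T$. Summing \eqref{eq:goal} over these $O(\log n)$ values of $r$ completes the proof.
\end{proof}

\begin{remark}\label{rem:limits}
The exponent $5$ arises as follows. One logarithm comes from Lemma \ref{lem:information} and one from the sum over $r$. Their product is squared in Lemma \ref{lem:chain}, where only alternate heights are independent. The fifth counts the scales $T_j$. To obtain $c_n\leq n^C\mu_c^n$ along these lines, one would need each scale to contribute a bounded factor on average, and we have not been able to prove this. The essential use of $d=2$ is in Lemma \ref{lem:surgery}: in higher dimensions, bridges taken from two different switches can collide.
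\end{remark}

\end{document}
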